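\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Lk}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\dc}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{df}{Definition}[section]
\newtheorem{teo}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lemma}[df]{Lemma}

\title{Lorentz covariance, null energy and the absence of infinite statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

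\begin{abstract}
We prove that, on Minkowski space of dimension $\geq 3$, every irreducible
DHR sector which is Poincar\'e covariant with positive energy has finite
statistics. The observables are assumed to satisfy Haag duality and the
Bisognano--Wichmann property. No assumption is made on the mass spectrum, the
particle content, the phase space or the existence of charged fields. The
proof concerns the conditional entropy of a charge as seen from a distant
wedge. A random walk on the Lorentz group produces states in which this
entropy grows more slowly than a prescribed power of the distance. Slow
growth confines the null energy of the canonical purification of the state
to a narrow part of the horizon. An uncertainty relation then forces the
purification to converge to a vacuum vector, and the index is finite.
\end{abstract}

\tableofcontents

\section{Introduction}
In algebraic quantum field theory a model is given by its net of local
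observables
\[
\dc\longmapsto\A(\dc),
\]
and its charges are equivalence classes of irreducible representations of the
net. Doplicher, Haag and Roberts \cite{DHR1,DHR2} considered the
representations $\pi$ which cannot be told from the vacuum representation
$\pi_0$ in the spacelike complement of any double cone:
\begin{equation}\label{dhr}
\pi|_{\dc'}\cong\pi_0|_{\dc'} .
\end{equation}
They showed that in spacetime dimension $\geq3$ such a sector obeys para-Bose
or para-Fermi statistics of finite order, or else has \emph{infinite
statistics}. In the first two cases there is a conjugate charge, and the
sector comes from a representation of a compact gauge group \cite{DR}. They
left open whether the third case occurs, also for the Poincar\'e covariant
sectors of positive energy which are the subject of \cite{DHR2}.

Infinite statistics was excluded by Fredenhagen \cite{Fre1} and by Buchholz
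and Fredenhagen \cite{BF} for sectors containing an isolated mass shell. As
far as we know this has remained the strongest general result, see the reviews
\cite{Dop,BFr}. Elsewhere the absence of infinite statistics is taken as a
hypothesis, for instance in the classification of subsystems \cite{CC}. In low
dimensions the hypothesis is false: conformal nets on the circle can have
irreducible covariant sectors with positive energy and infinite statistics
\cite{Fre2,Car,LX}.

The aim of this paper is to settle the covariant problem for nets with the
Bisognano--Wichmann property. We show that \emph{in spacetime dimension
$\geq 3$, for a Haag dual net with the Bisognano--Wichmann property, every
irreducible, Poincar\'e covariant, positive energy representation satisfying
(\ref{dhr}) has finite statistics} (Theorem \ref{main}). The two conditions on
the net hold for the dual net of a net generated by Wightman fields
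\cite{BW}. Massless particles are allowed, and the sector need not contain
particles at all.

The closest earlier work is the modular analysis of sectors by Guido and Longo
\cite{GL1}, Longo \cite{Lo2}, and Bertozzini, Conti and Longo \cite{BCL}. A
covariant sector, of finite statistics or not, has a candidate conjugate given
by the modular conjugation of a wedge \cite{GL1}. Its boosts define a weight
$\tau$ on the wedge algebra, whose total mass is the statistical dimension
when the latter is finite \cite{Lo2,BCL}. So we have to prove that $\tau$ is
finite. These facts hold on the circle too, hence the directions along the
edge of the wedge must enter the proof. They do so through the generators of
null deformations of the edge, which were studied in the vacuum sector by
Casini, Test\'e and Torroba \cite{CTT}. In Section \ref{B} we construct these
generators for bounded deformations in the charged sector, and in its product
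with the candidate conjugate (Proposition \ref{lift}). No stress tensor is
needed.

A state of the sector has an entropy relative to $\tau$, and the variation of
this entropy is a null energy, as in the work of Ceyhan and Faulkner
\cite{CF}. We cannot control mean values of either quantity. In Section
\ref{C} we therefore work with bounds that hold up to a small error in norm,
in the spirit of smooth entropies \cite{Ren}. We show that an upper bound on
one side of the charge gives a lower bound on the other (Lemma \ref{weak}),
and that bounded entropy forces small null energy (Proposition \ref{pigeon}).

Section \ref{D} uses Lorentz covariance. By irreducibility a boost can almost
be undone by a local observable. From this we obtain a vector which, seen from
any distance $R$, is a superposition of states boosted by nearly a factor $R$
in many different directions (Lemma \ref{walk}). Entropy produced at distance
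$R$ would have to carry momentum in all these directions at once. Hence the
entropy is at most a small power of $R$ (Theorem \ref{growth}).

In Section \ref{E} this bound localizes the null energy along the edge, while
the spectrum condition spreads it out. The two are compatible only if the null
energy decays fast enough to make $\tau$ finite. Appendix \ref{X} states the
results we quote from modular theory and from the theory of random matrix
products.

\section{Null energy in a charged sector}\label{B}
We first fix the setting. We then place the vacuum, the sector and its
candidate conjugate in a single standard form, and introduce there the
generators of the deformations of a wedge.

\subsection{Preliminaries: the net, the sector and its weights}\label{Ba}
\textbf{The net - } Let $\dc\mapsto\A(\dc)$ be a net of von Neumann algebras
on a separable Hilbert space $\Hil_0$, indexed by the double cones of
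Minkowski space of dimension $\geq3$. For an unbounded region $S$, $\A(S)$ is
the von Neumann algebra generated by the $\A(\dc)$ with $\dc\subset S$. We
assume:
\begin{itemize}
\item \emph{Haag duality}: $\A(\dc)=\A(\dc')'$.
\item \emph{Covariance} under a continuous positive energy representation
$U_0$ of the proper orthochronous Poincar\'e group, with a translation
invariant unit vector $\Omega$, unique up to a phase and cyclic for the net.
We write $\omega$ for its state.
\item The \emph{Bisognano--Wichmann property}: for each wedge $W$ the modular
group of $(\A(W),\Omega)$ is $\Delta_W^{it}=U_0(\Lambda_W(t))$, where
$\Lambda_W$ are the boosts preserving $W$, rescaled by $2\pi$. The modular
conjugation acts on the net and on $U_0$ as the reflection in the edge of $W$
(compare \cite{GL2}).
\end{itemize}
As is well known, $\A(W)$ is then a factor, $\A(W)'=\A(W')$, and $\Omega$ is
cyclic for any region containing a translate of every double cone.

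We use the coordinates $u=x^0-x^1$, $v=x^0+x^1$, $x=x^2$; the others are
spectators. Translations $y=(y_u,y_v,y_x)\in\R^3$ are represented by
$e^{iP\cdot y}$ with $P\cdot y=P_uy_u+P_vy_v+P_xy_x$, and $H=P_u+P_v$. The
spectrum condition gives
\begin{equation}\label{spec}
P_u\geq0,\qquad P_v\geq0,\qquad P_x^2\leq4P_uP_v .
\end{equation}
Let $\dc_r$ be the double cone of radius $r$ about the origin, and
\[
W_{L,c}=\{u>L,\ v<-c\},\qquad W_o=W_{0,0}.
\]
These wedges recede from the origin as $L$ and $c$ increase. Their modular
groups multiply $P_v$ by $e^{2\pi t}$ and $P_u$ by $e^{-2\pi t}$. Spectral
projections are written as $\one(P>a)$.\\[5pt]
\textbf{The sector - } Throughout, $\pi$ is an irreducible representation on
$\Hil_\pi$ satisfying (\ref{dhr}), covariant under a continuous positive
energy representation $U$ of the covering of the Poincar\'e group. We put
$\beta_g=\operatorname{Ad}U(g)$. For a double cone or wedge $S$, let $\V(S)$
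be the space of bounded $V:\Hil_0\to\Hil_\pi$ with $VA=\pi(A)V$ for all local
$A$ spacelike to $S$. It contains unitaries. Hence $\pi$ extends normally to
each wedge algebra, and the extensions to two regions agree on the
intersection of their algebras if some double cone is spacelike to both. Set
\[
\B(W)=\pi(\A(W'))'\supset\pi(\A(W)).
\]
By irreducibility $\bigcap_{L,c}\B(W_{L,c})=\C\one$.\\[5pt]
\textbf{The weights - } Let $D_W^{it}=U(\Lambda_W(t))$, so that
$D_{W'}=D_W^{-1}$. We recall the following from \cite{Lo2} and
\cite[Section 5]{BCL}. By the theorems of Connes and Haagerup, $D_W$ is the
spatial derivative of a unique normal, semifinite, faithful weight $\tau_W$ on
$\B(W)$ with respect to $\omega$ on $\pi(\A(W'))$. Thus
\begin{equation}\label{tau}
\tau_W(VV^*)=\norm{D_W^{1/2}V\Omega}^2\in[0,\infty],\qquad V\in\V(W).
\end{equation}
Moreover $\tau_W=\omega\circ T_W$ for an operator valued weight $T_W$ from
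$\B(W)$ to $\pi(\A(W))\cong\A(W)$. For $V\in\V(W)$ and $V'\in\V(W')$,
(\ref{tau}) gives
\begin{equation}\label{cs}
|\ip{V'\Omega}{V\Omega}|^2\leq\tau_{W'}(V'V'^*)\,\tau_W(VV^*)
\end{equation}
whenever both factors are finite. From now on $W,W_1,W_2$ denote translates
of $W_o$.

\subsection{The sector together with its conjugate}\label{Bb}
Realize $\pi$ as an endomorphism $\rho$ localized in a double cone with
closure in $W_o$, and write $U(g)=z_gU_0(g)$. Let $J$ be the modular
conjugation of $\A(W_o)$ and $j$ the reflection it implements. As in
\cite{GL1}, $\bar\rho=J\rho(J\cdot J)J$ is localized in $W_o'$ and covariant,
with cocycle $\bar z_g=Jz_{jgj}J$. The product $\rho\bar\rho$ is covariant with
cocycle $\rho(\bar z_g)z_g$.

Let $\hat\Hil=\bigoplus_{i,k=1}^2\Hil_{ik}$ be the space of $2\times2$
matrices with entries in $\Hil_0$. We let $\Hil_{11}$, $\Hil_{21}=\Hil_\pi$,
$\Hil_{12}$, $\Hil_{22}$ carry the identity, $\rho$, $\bar\rho$,
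$\rho\bar\rho$ respectively, and call $\hat U$ the direct sum of the four
representations of the group, with generators $\hat P$. The algebra
$\Lk(W_o)=M_2(\A(W_o))$ acts standardly by left multiplication, with
conjugation $(\hat J\eta)_{ik}=J\eta_{ki}$. For $g$ near the identity we have
$z_g\in\A(W_o)$ and $\rho(\bar z_g)=\bar z_g$, so that
\begin{equation}\label{hatU}
\hat U(g)=Z_g\,\hat JZ_{jgj}\hat J\,U_0(g),\qquad
Z_g=\operatorname{diag}(\one,z_g).
\end{equation}
Hence $\hat U(\Lambda_{W_o}(t))$ is the modular group of the weight
$\hat\tau=\omega\oplus\tau_{W_o}$ in this standard form. Let $\Gamma$ be the
GNS map of $\hat\tau$ into $\hat\Hil$.

Translating by $\hat U$ we get $\Lk(W)$, $\Gamma_W$, $\hat\Delta_W$ and
$\hat J_W$. The algebra $\Lk(W)$ acts faithfully on $\Hil_0\oplus\Hil_\pi$, as
the commutant of $(\pi_0\oplus\pi)(\A(W'))$. We identify its corners
$e_{22}\Lk(W)e_{11}$ and $e_{22}\Lk(W)e_{22}$ with $\V(W)$ and $\B(W)$. A
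normal positive functional on $\B(W)$ is induced by a unique vector of
$\Hil_{22}$ in the natural cone of $\Lk(W)$, which we call its
\emph{cone vector}.

\begin{lemma}\label{nest}
Let $W_2\subset W_1$. Then $\Lk(W_2)\subset\Lk(W_1)$ and $\Gamma_{W_1}$
extends $\Gamma_{W_2}$. If $X\in\B(W_2)_+$ and $T_{W_2}(X)$ is bounded, then
$T_{W_1}(X)=T_{W_2}(X)$. Furthermore $\hat U$ satisfies (\ref{spec}).
\end{lemma}
\begin{proof}
We may take $W_1=W_o$ and $W_2=W_o+y$ with $y\in\overline{W_o}$. This includes
translations along the edge, so the proof also shows that the translated
objects are well defined. The inclusion of algebras follows from (\ref{hatU})
for small $y$, and then by iteration. On $\Hil_{21}\oplus\Hil_{12}$ the energy
is positive, so there, by (M2) of the Appendix, the Tomita operator $\hat S_1$
of $W_1$ extends that of $W_2$. If $V\in\V(W_2)$ and $\tau_{W_2}(VV^*)<\infty$,
then by (\ref{tau})
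\[
\Gamma_{W_2}(V^*)=\hat S_2V\Omega=\hat S_1V\Omega=\Gamma_{W_1}(V^*).
\]
Both maps send $Ae_{11}$ to $A\Omega$, and any $X\in\B(W_2)$ equals
$V_0(X^*V_0)^*$ with $V_0\in\V(W_2)$ unitary. So $\Gamma_{W_1}$ extends
$\Gamma_{W_2}$. The Tomita operators are thus nested on all of $\hat\Hil$, and
(M2) gives $\hat P_v\geq0$. Lorentz covariance gives (\ref{spec}). Finally,
$\tau_{W_1}$ and $\tau_{W_2}$ agree on $\pi(A)^*X\pi(A)$ for $A\in\A(W_2)$. So
the closed form $T_{W_1}(X)$ agrees with the bounded form $T_{W_2}(X)$ on the
dense subspace $\A(W_2)\Omega$.
\end{proof}

\subsection{Deforming the edge of a wedge}\label{Bc}
Fix $W=W_{L,c}$ and put $\N=\A(W)$, $\Delta=\Delta_W$. By a \emph{profile} we
mean a continuous, piecewise affine function of $x$ with finitely many pieces.
For an affine profile $a$ of slope $k$, consider the Poincar\'e transformation
\[
g_a(u,v,x)=\bigl(u,\ v+a(x)+\tfrac{k^2}{4}(u-L),\ x+\tfrac k2(u-L)\bigr).
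\]
We have $g_ag_b=g_{a+b}$, and $\Lambda_W(t)$ conjugates $g_a$ to
$g_{e^{2\pi t}a}$. The complement of the wedge $g_aW$ is
\begin{equation}\label{tilt}
g_aW'=\bigl\{u<L,\ \ v+c>a(x)+\tfrac{k^2}{4}(L-u)\bigr\}.
\end{equation}

\subsubsection{The vacuum sector}
The next lemma is a special case of the structure found in \cite{CTT}. We give
a proof that involves no domain questions.

\begin{lemma}\label{vac}
There are commuting selfadjoint operators $P_f$ on $\Hil_0$, depending
linearly on the profile $f$, which annihilate $\Omega$ and commute with all
$U_0(g_a)$. They satisfy $P_1=P_v$ and
$\Delta^{it}P_f\Delta^{-it}=e^{2\pi t}P_f$, and are covariant under
$x$-translations. The algebras $\N_f=e^{iP_f}\N e^{-iP_f}$ increase with $f$,
and for convex $f$
\begin{equation}\label{join}
\N_f=\bigvee\{\A(g_aW)\ |\ a\text{ affine},\ a\leq f\}.
\end{equation}
\end{lemma}
\begin{proof}
For convex $f$ take (\ref{join}) as the definition. By (\ref{tilt}), $\Omega$
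is cyclic and separating for $\N_f$; let $\Delta_f$ be the modular operator.
For affine $a\leq f$, $\Delta_a^{it}$ maps $\N_f$ onto
$\N_{a+e^{2\pi t}(f-a)}$, so (M1) applies to $\N_a\subset\N_f$ and gives a
generator $Q_a$. For $f\geq0$ put $P_f=Q_0$. With $s=1-e^{2\pi t}$,
\[
e^{isP_f}=\Delta_f^{it}\Delta_a^{-it}\,\Delta_a^{it}\Delta^{-it}
=e^{isQ_a}U_0(g_{sa}).
\]
If the product of two unitary groups agrees near $0$ with a third, then the
two commute, as one sees by taking adjoints. The affine minorants of a
nonconstant $f\geq 0$ span all affine functions, so $P_f$ commutes with every
$U_0(g_a)$; for constant $f$ this is clear. Therefore $e^{iP_f}$ maps $\N_a$
onto $\N_{a+f}$. For convex $h$ it maps $\N_h$ onto
$\bigvee_{a\leq h}\N_{a+f}=\N_{f+h}$, because an affine minorant of $f+h$ is a
sum of affine minorants of $f$ and $h$.

If also $h\geq0$, the unitary $Z=e^{-iP_{f+h}}e^{iP_f}e^{iP_h}$ preserves $\N$
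and $\Omega$, so it commutes with $\Delta^{it}$. But
$\Delta^{it}Z\Delta^{-it}\to\one$ as $t\to-\infty$. Hence $Z=\one$. Every
profile is a difference of nonnegative convex ones, and we extend $P_f$ by
linearity. Monotonicity of $\N_f$ reduces to the convex case on adding a
convex profile.
\end{proof}

\subsubsection{The charged sector}
Let $\Rc_L=\bigvee_c\pi(\A(W'_{L,c}))$ be the algebra of the half-space
$\{u<L\}$ on $\Hil_\pi$.

\begin{lemma}\label{half}
$\Rc_L$ is a factor and contains the translations $e^{isP_v}$.
\end{lemma}
\begin{proof}
Let $\gamma_s=\operatorname{Ad}e^{isP_u}$. The algebras
$\Rc_{L+s}=\gamma_s(\Rc_L)$ increase with $s$ and generate $B(\Hil_\pi)$. By
(M3), applied to an abelian algebra, a unitary whose images under $\gamma$
commute with each other is $\gamma$-invariant. This applies to a central
unitary of $\Rc_L$, which therefore commutes with all $\Rc_{L+s}$ and is a
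scalar. Next, let $P^L$ be the minimal generator in $\Rc_L$ of the
$v$-translations. Then $\gamma_s(P^L)=P^{L+s}$, and for $s>0$ this operator
commutes with $P^L$, since both implement the same automorphisms of $\Rc_L$.
So $P^L$ does not depend on $L$, and $e^{-isP^L}e^{isP_v}$ is a scalar.
\end{proof}

Let $F\geq0$ be a bounded profile. Choose $m\geq\sup F$ and put
$W_1=W_{L,c-m}$. Let $\Lk_F$ consist of the elements of $\Lk(W_1)$ which
commute on $\Hil_0\oplus\Hil_\pi$ with $(\pi_0\oplus\pi)(\N_F')$. It contains
$\Lk(W)$, and its diagonal corners are $\N_F$ and $\B_F=\pi(\N_F')'$. Define
\begin{align*}
\mathfrak b&=\{\operatorname{diag}(\lambda,Y)\ |\ \lambda\in\C,\ Y\in\B(W),\
T_W(YY^*)\text{ bounded}\},\\
\mathfrak a_F&=\operatorname{span}\{b_1Ab_2^*\ |\ b_1,b_2\in\mathfrak b,\
A\in\Lk_F\}.
\end{align*}
As $T_W$ is semifinite, $\mathfrak a_F$ is a weakly dense $*$-subalgebra of
$\Lk_F$ and $\Gamma_{W_1}(\mathfrak a_F)$ is dense in $\hat\Hil$. So the latter
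is a left Hilbert algebra, independent of $m$ by Lemma \ref{nest}. We denote
its GNS map, standard subspace and modular objects by $\Gamma_F$, $\K_F$,
$\hat\Delta_F$, $\hat J_F$, and the restriction of its weight to $\B_F$ by
$\tau_F$. For $F=0$ the Hilbert algebra is invariant under
$\hat\Delta_W^{it}$, hence a core, and $\Gamma_0=\Gamma_W$. By (M4),
\begin{equation}\label{ext}
\Gamma_F\subset\Gamma_G\subset\Gamma_{W_1},\qquad 0\leq F\leq G\leq m .
\end{equation}

\begin{prop}\label{lift}
For the bounded profiles $F\geq 0$ there are positive operators $\hat P_F$ on
$\hat\Hil$, reduced by the $\Hil_{ik}$, with the following properties.\\
(a) $\hat\Delta_F^{it}=e^{i(1-e^{2\pi t})\hat P_F}\hat\Delta_W^{it}$, and
$\hat J_{sF}=e^{2is\hat P_F}\hat J_W$ for $s\geq0$.\\
(b) They commute, $\hat P_{F+G}=\hat P_F+\hat P_G$, $\hat P_1=\hat P_v$, and
they are covariant under $x$-translations.\\
(c) On $\Hil_\pi$ they commute with all $U(g_a)$.
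\end{prop}
\begin{proof}
We have $\hat\Delta_W^{it}\K_F=\K_{e^{2\pi t}F}$, so (M1) gives $\hat P_F$ and
(a). Covariance holds by construction. The blocks reduce $\hat\Delta_F$
because $e_{ii}\mathfrak a_Fe_{kk}\subset\mathfrak a_F$, and on $\Hil_0$ we
recover $P_F$. For $t\leq0$ the boost $\Lambda_{W_1}(t)$ enlarges $\Lk_F$ and,
by Lemma \ref{nest}, also $\mathfrak b$. So (M1) applies to the inclusion of
$\K_F$ in the standard subspace of $W_1$, and yields $Q\geq0$ with
$e^{ism\hat P_v}=e^{isQ}e^{is\hat P_F}$ for $s<1$. Hence $\hat P_F$ commutes
with $\hat P_v$, and $\hat P_F\leq m\hat P_v$.

Write $P_F^\pi$ for the restriction to $\Hil_\pi$. The group
$\hat\Delta_F^{it}$ normalizes $(\pi_0\oplus\pi)(\N_F')$, so it acts on
$\pi(\N_F')$ as $\Delta_F^{it}$ acts on $\N_F'$. By (a),
\begin{equation}\label{impl}
e^{isP_F^\pi}\pi(A)e^{-isP_F^\pi}=\pi(e^{isP_F}Ae^{-isP_F})
\end{equation}
for $|s|<1$ and $A\in\N_{2m}'$. Conjugating with $v$-translations and
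iterating, we get (\ref{impl}) for all $s$ and all
$A\in\bigcup_{c'}\A(W'_{L,c'})$. By (M3), $P_F^\pi=P'+P''$, where $P'$ is the
minimal generator in $\Rc_L$ and $P''\geq0$ is affiliated with $\Rc_L'$. Now
$P''\leq mP_v$, while $P_v$ is affiliated with the factor $\Rc_L$ and, by boost
covariance, has spectrum down to $0$. This forces $P''=0$. Thus $P_F^\pi$ is
the minimal generator of the automorphisms (\ref{impl}), and is determined by
them.

The unitaries $U(g_a)$ and $e^{iP_G^\pi}$ normalize $\Rc_L$ and, by Lemma
\ref{vac}, their actions commute with (\ref{impl}) on the local observables of
the half-space. So they commute with $P_F^\pi$. This proves (c). Also
$P_F^\pi+P_G^\pi$ and $P_{F+G}^\pi$ differ by a constant, which vanishes by
boost covariance, and $P_1^\pi=P_v$.

So (b) holds on $\Hil_{11}\oplus\Hil_{21}$ and, applying $\hat J_W$, on
$\Hil_{12}$. The unitary $e^{-i\hat P_F}=\hat J_W\hat J_{F/2}$ conjugates
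$\Lk(W)$ into itself. Two block diagonal unitaries with this property which
agree on these three blocks induce the same endomorphism of $\Lk(W)$. They are
then equal, since $\Lk(W)(\Hil_{11}\oplus\Hil_{12})$ is total. This proves (b).
\end{proof}

The cone vector has nearly the least null energy among the vectors inducing a
given state. The proof is the Beurling--Deny argument, see \cite{Cip}.

\begin{lemma}\label{dia}
Let $\eta\in\hat\Hil$ and let $\xi$ be the vector in the natural cone of
$\Lk(W)$ inducing the same functional on $\Lk(W)$. Then
\[
\ip{\xi}{(\one-e^{-s\hat P_F})\xi}\leq2\ip{\eta}{(\one-e^{-s\hat P_F})\eta},
\qquad s\geq0 .
\]
\end{lemma}
\begin{proof}
Rescaling $F$ we may take $s=2$. Continuing Proposition \ref{lift}a to
$t=-i/4$ gives
$\hat\Delta_F^{1/4}\supset e^{i\hat P_F}e^{-\hat P_F}\hat\Delta_W^{1/4}$. For
positive $A,B$ in the domain of $\Gamma_W$, (\ref{ext}) yields
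\[
\ip{\hat\Delta_W^{1/4}\Gamma_W(A)}{e^{-2\hat P_F}\hat\Delta_W^{1/4}\Gamma_W(B)}
=\ip{\hat\Delta_F^{1/4}\Gamma_F(A)}{\hat\Delta_F^{1/4}\Gamma_F(B)}\geq0 .
\]
So $e^{-2\hat P_F}$ preserves the natural cone, and the same proof works after
tensoring with $M_2(\C)$. There the real vector
$\zeta=\left(\begin{smallmatrix}0&\eta\\ \hat J_W\eta&0\end{smallmatrix}\right)$
has a Jordan decomposition $\zeta_+-\zeta_-$, and $\zeta_++\zeta_-$ is
diagonal with first entry $\xi$. Since $\zeta_+\perp\zeta_-$ and
$\ip{\zeta_+}{e^{-2\hat P_F}\zeta_-}\geq0$, the form of $\one-e^{-2\hat P_F}$
is not larger on $\zeta_++\zeta_-$ than on $\zeta$.
\end{proof}

Everything in Section \ref{Bc} has a mirror version on the other horizon
$\{v=-c\}$. One replaces $(u,v,L,c)$ by $(-v,-u,c,L)$ and reverses the signs of
the group parameters. We call the resulting operators $\hat P_F^-$; thus
$\hat P_1^-=\hat P_u$.

\section{Entropy and null energy}\label{C}
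We introduce two quantities measuring how far the entropy of a state is from
being bounded above, or below, by a given number. After estimating them we
show what they say about cone vectors.

\subsection{Entropy bounds}\label{Ca}
\begin{df}
Let $(\M,\tau)$ be one of the pairs $(\B(W),\tau_W)$, $(\B_F,\tau_F)$, let
$\ph$ be a normal positive functional on $B(\Hil_\pi)$ and $\ell>0$. With $p$
ranging over the projections of $\M$, we set
\begin{align*}
e^+(\ph,\M,\ell)&=\inf\{\ph(\one-p)^{1/2}\ |\ \tau(p)\leq e^{\ell}\},\\
e^-(\ph,\M,\ell)&=\sup\{\ph(p)^{1/2}\ |\ \tau(p)\leq e^{-\ell}\}.
\end{align*}
\end{df}
We also write a vector in place of its functional. Replacing $\ph$ by $\ph'$
changes $e^\pm$ by at most $\norm{\ph-\ph'}^{1/2}$. To treat mixtures we
combine projections $p_1,\dots,p_n$ into $p=\one(\sum p_i\geq\mu)$, which
satisfies
\begin{equation}\label{mix}
\tau(p)\leq\mu^{-1}\sum_i\tau(p_i),\qquad\norm{(\one-p)p_i}\leq\mu^{1/2}.
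\end{equation}

\begin{lemma}\label{prop}
Let $W_2\subset W_1$, let $p\in\Lk(W_1)$ be a projection of finite weight,
$\bar p=\hat J_{W_1}p\hat J_{W_1}$ and $\eta\in e_{22}\hat\Hil$. For any
$\ell>0$ there is a projection $q\in\B(W_2)$ with
$\tau_{W_2}(q)\leq8e^{2\ell}\norm{\eta}^2\hat\tau(p)$ and
\[
\norm{(\one-q)\eta}\leq\norm{(\one-\bar p)\eta}
+\norm{\one(\hat\Delta_{W_2}>e^\ell)\eta}+e^{-\ell/2}.
\]
\end{lemma}
\begin{proof}
Approximate $\one(\hat\Delta_{W_2}\leq e^\ell)\eta$ in the graph norm of
$\hat\Delta_{W_2}^{1/2}$. We find $Y\in e_{22}\Lk(W_2)$ with
$\Gamma_{W_2}(Y)$ within $e^{-\ell/2}/2$ of that vector and
$\tau_{W_2}(YY^*)\leq2e^\ell\norm{\eta}^2$. Put $q=\one(YY^*\geq\mu)$ with
$\mu=e^{-\ell}/4\hat\tau(p)$. By Lemma \ref{nest},
$\bar p\,\Gamma_{W_2}(Y)=Y\hat J_{W_1}\Gamma_{W_1}(p)$, so
$\norm{(\one-q)\bar p\,\Gamma_{W_2}(Y)}\leq e^{-\ell/2}/2$. The triangle
inequality concludes the proof.
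\end{proof}

We say that $\Phi\in\Hil_\pi$ has \emph{size at most} $r\geq1$ if
$\Phi=V\Omega$ with $V\in\V(\dc_r)$, $\norm{V}\leq r$, and
$\norm{U(e^X)VU_0(e^X)^*-V}\leq r|X|$ for all $X$ in the Poincar\'e Lie algebra,
on which we fix a norm.

\begin{lemma}\label{crude}
There is a constant $C$ such that, if $\Phi$ has size at most $r$,
$|L|,|c|\leq r$ and $\ell\geq Cr^2$, then
$e^\pm(\Phi,\B(W_{L,c}),\ell)\leq Cr^2/\ell$.
\end{lemma}
\begin{proof}
For all these wedges $\norm{(\log D_W)\Phi}=O(r^2)$. The bound on $e^+$ follows
from Lemma \ref{prop} with $p=e_{11}$ and $\ell/4$ in place of $\ell$. For
$e^-$, take $W_1=W_{-r,-r}\supset\dc_r$ and
$\Phi'=\one(D_{W_1}\geq e^{-\ell/2})\Phi$. If $\tau(p)\leq e^{-\ell}$, then
$|\ip{\Phi'}{p\Phi}|\leq re^{-\ell/4}$ by (\ref{tau}). Hence
$\norm{p\Phi}\leq\norm{\Phi-\Phi'}+r^{1/2}e^{-\ell/8}$.
\end{proof}

The next lemma is an analogue of the weak monotonicity of entropy. It uses the
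sharp localization of the charge.

\begin{lemma}\label{weak}
Let $W=W_{L,c}$ and $0\leq F\leq f$, with $F$ bounded and $f$ convex. Let
$V\in\V(\dc)$, where $\dc\subset g_aW'$ for all affine $a\leq f$, and let
$W_1\supset\dc\cup W_{L,c-\sup F}$. For projections $p\in\B(W_1')$ and
$q\in\B_F$ of finite weight,
\[
|\ip{pV\Omega}{qV\Omega}|\leq\norm{V}^2\,\tau_{W_1'}(p)^{1/2}\,\tau_F(q)^{1/2}.
\]
\end{lemma}
\begin{proof}
By (\ref{tilt}) there is a double cone $\dc_1$ contained in $W_1'$ and in all
$g_aW'$ with $a\leq f$. Take a unitary $V_1\in\V(\dc_1)$ and put $z=V_1^*V$.
By (\ref{join}) and Haag duality, $z\in\N_F'\cap\A(\dc_2)$ for a double cone
$\dc_2\supset\dc\cup\dc_1$.

Let $Y\in e_{22}\mathfrak a_Fe_{22}$. By Lemma \ref{nest}, $h=T_{W_1}(YY^*)$ is
bounded and equals $T_{W_2}(YY^*)$ for $W_2\supset W_1\cup\dc_2$. Since $Y$
commutes with $\pi(\N_F'\cap\A(\dc_2))$ and $T_{W_2}$ is a bimodule map, $h$
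commutes with the unitaries of $\N_F'\cap\A(\dc_2)$, and so with $z$. For
$A\in\A(W_1)$, (\ref{cs}) gives
\[
|\ip{pV_1A\Omega}{YV\Omega}|^2=|\ip{pV_1\Omega}{\pi(A^*)YV\Omega}|^2
\leq\tau_{W_1'}(p)\norm{V}^2\ip{A\Omega}{hA\Omega}.
\]
By continuity we may replace $A\Omega$ by $z\Omega$ at the two ends. As
$\ip{z\Omega}{hz\Omega}\leq\norm{V}^2\omega(h)$, we obtain
\[
|\ip{Y^*pV\Omega}{V\Omega}|\leq
\norm{V}^2\tau_{W_1'}(p)^{1/2}\norm{\Gamma_F(Y^*)}.
\]
By (M4) we can let $Y^*\to q$ strongly with $\Gamma_F(Y^*)\to\Gamma_F(q)$.
\end{proof}

\subsection{From bounded entropy to small energy}\label{Cb}
We begin with a statement on closed operators, a quantitative form of the
resolvent argument of Petz \cite{Pet}.

\begin{lemma}\label{graph}
Let $S_s$, $0\leq s\leq1$, be closed injective operators between two Hilbert
spaces, with $S_{s'}\subset S_s$ for $s\leq s'$. Let $S_s=J_s\Delta_s^{1/2}$
be the polar decomposition on the closure of the domain. Let $\eta$ lie in the
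closure of the domain of $S_1$, with $\norm{\eta}\leq2$, and suppose that
$\ell\geq1$ and
\[
\norm{\one(\Delta_1>e^\ell)\eta}\leq\delta,\qquad
\norm{\one(\Delta_0<e^{-\ell})\eta}\leq\delta .
\]
Then there is an interval of length $\ell^{-3}$ on which $J_s\eta$ and
$\Delta_s^{it}\eta$, for each $|t|\leq1$, vary by at most
$C(\delta+\ell^{-1/2})$. The constant $C$ is absolute.
\end{lemma}
\begin{proof}
The projection of $(\eta,0)$ onto the graph of $e^{r/2}S_s$ is
\[
\zeta_s(r)=\Bigl(\frac{1}{1+e^r\Delta_s}\,\eta,\
J_s\frac{(e^r\Delta_s)^{1/2}}{1+e^r\Delta_s}\,\eta\Bigr),
\]
at squared distance $d_s(r)=\ip{\eta}{e^r\Delta_s(1+e^r\Delta_s)^{-1}\eta}$.
The graphs are nested, so
$\norm{\zeta_s(r)-\zeta_{s'}(r)}^2=d_{s'}(r)-d_s(r)$ for $s\leq s'$.
Monotonicity of $d_s(\pm2\ell)$ gives
$\norm{\one(|\log\Delta_s|>2\ell)\eta}\leq C(\delta+e^{-\ell/2})$ for all $s$.
The increasing function $s\mapsto\int_{-3\ell}^{3\ell}d_s(r)\,dr$ has values in
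$[0,24\ell]$, so on some interval of length $\ell^{-3}$ it varies by at most
$48\ell^{-2}$. For $s,s'$ in that interval,
\[
\int_{-3\ell}^{3\ell}\norm{\zeta_s(r)-\zeta_{s'}(r)}\,dr\leq C\ell^{-1/2}.
\]
Now the two functions of $\lambda>0$
\[
\int_{-3\ell}^{3\ell}\frac{(e^r\lambda)^{1/2}}{1+e^r\lambda}\,dr,\qquad
it\int_{-3\ell}^{3\ell}\frac{e^{-itr}}{1+e^r\lambda}\,dr
\]
are bounded by $\pi$. For $|\log\lambda|\leq2\ell$ they equal $\pi$ and
$e^{3it\ell}-\frac{\pi t}{\sinh\pi t}\lambda^{it}$ respectively, up to
$O(e^{-\ell/2})$; for the second one, integrate by parts. The claim follows.
\end{proof}

We apply this to a decreasing family $(\M_s,\tau_s,\Gamma_s,\hat J_s)$ of one
of two kinds: $\M_s=\B(W+sy)$ with $y\in\overline{W_o}$ lightlike, or
$\M_s=\B_{(1-s)F}$. Let $\ph$ be faithful on $\M_0$ and induced by a vector
$\eta$ in some normal representation. Let $\xi_s$ be its cone vector for
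$\M_s$. Define $S_s$ as the closure of $X\eta\mapsto\Gamma_s(X^*)$, regarded as
a linear map into the conjugate space. Then $\Delta_s$ is a relative modular
operator, and
\begin{equation}\label{rel}
\Delta_s^{it}\eta=[D\tau_s:D\ph]_t\,\eta,\qquad
J_sX\eta=\hat J_sX\xi_s,\quad X\in\M_s .
\end{equation}
In particular $J_s\eta=\xi_s$. Note also that
\begin{equation}\label{JJ}
\norm{\hat J_{s'}\hat J_s\xi_s-\xi_s}\leq2\norm{\xi_s-\xi_{s'}},
\end{equation}
where $\hat J_{s'}\hat J_s$ is $\hat U(2(s'-s)y)$ for the first kind of family
and $e^{2i(s-s')\hat P_F}$ for the second.

\begin{prop}\label{pigeon}
Let $\norm{\eta}\leq2$ and $\ell\geq1$. There is an interval of length
$(3\ell)^{-3}$ on which $\xi_s$ and $[D\tau_s:D\ph]_t\eta$, for each
$|t|\leq1$, vary by at most
\[
C\bigl(e^+(\ph,\M_1,\ell)+e^-(\ph,\M_0,\ell)^{1/2}+\ell^{-1/2}\bigr).
\]
\end{prop}
\begin{proof}
Here $d_s(r)$ is the infimum of $\norm{(\one-Y)\eta}^2+e^r\tau_s(YY^*)$ over
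$Y\in\M_s$. Taking projections for $Y$ gives
$d_1(-3\ell)\leq(e^+)^2+e^{-2\ell}$. In computing $d_0(3\ell)$ we may assume
$\tau_0(YY^*)\leq4e^{-3\ell}$ and $\norm{Y\eta}\leq4$. Then
$p=\one(YY^*\geq4e^{-2\ell})$ has weight at most $e^{-\ell}$, and
$|\ip{\eta}{Y\eta}|\leq4\norm{p\eta}+8e^{-\ell}$. So
$\norm{\eta}^2-d_0(3\ell)\leq8e^-+16e^{-\ell}$. These two estimates give the
hypothesis of Lemma \ref{graph} with $3\ell$ in place of $\ell$.
\end{proof}

\section{The growth of the entropy}\label{D}
In this section we construct a vector whose entropy in $W_{R,R}$ is bounded by
a small power of $R$. Fix $0<\eps<1/100$. Constants $C$ may depend on $\eps$
but not on the large parameter $R$.

A quantity is \emph{negligible} if it is $O((\log R)^{-N})$ for every $N$,
uniformly in the other parameters involved. We write $\approx$ for equality up
to a negligible error in norm. For a selfadjoint $P$ we write
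``$P\preceq a$ on $\eta$'' if $\one(|P|>a)\eta\approx0$. This holds if
$e^{isP}\eta\approx\eta$ for $|s|\leq1/a$, and it implies
$e^{isP}\eta\approx\eta$ for $|s|\leq R^{-\eps}/a$. For commuting operators
such bounds add. In the situation of Lemma \ref{dia},
\begin{equation}\label{dia2}
\hat P_F\preceq a\ \text{ on }\eta\quad\Longrightarrow\quad
\hat P_F\preceq aR^\eps\ \text{ on }\xi .
\end{equation}

\subsection{A random walk on the Lorentz group}\label{Da}
By a \emph{direction} we mean a future lightlike vector of $\R^3$ with $x^0=1$.
The directions form a circle.

\begin{lemma}\label{walk}
There are $0<\kappa\leq\eps/2$ and a unit vector $\Psi\in\Hil_\pi$ in the
domain of $H$ such that the following holds for large $R$.\\
(a) $\Psi\approx\Phi$ for a vector $\Phi$ of size at most $R$.\\
(b) There are a number $m\geq R^{-C}$ and at most $1/m$ vectors $\Psi_w$ with
$\Psi\approx\Psi^R:=m\sum_w\Psi_w$. They have norm at most $R^\kappa$ and size
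at most $\exp R^{\eps/2}$.\\
(c) Each $w$ has a direction $n_w$, and $m\,\#\{w\,|\,n_w\in I\}\leq
R^{-4\kappa}$ for each arc $I$ of length $R^{-\eps}$.\\
(d) Up to an error of norm $R^{-1}$, $\Psi_w$ is an average of vectors
$\pi(A)\Phi$, where $A\in\A(\dc_R)$, $\norm{A}\leq1$,
$\norm{\Phi}\leq R^\kappa$ and $\Phi=\one(P\cdot n_w\leq R^{-1+\eps})\Phi$.
\end{lemma}
\begin{proof}
Choose $g_1,g_2$ generating a Zariski dense subgroup of $SO_0(2,1)$, lift them
to the covering group, and put $g_3=g_1^{-1}$, $g_4=g_2^{-1}$. Let $\gamma$ be
the Lyapunov exponent in (R) of the Appendix, and $N$ the largest integer with
$e^{\gamma N}\leq R^{1-\eps/4}$. Give each word $w\in\{1,2,3,4\}^N$ the weight
$m=4^{-N}$, and let $n_w$ be the boost direction of
$g_w=g_{w_1}\cdots g_{w_N}$. Call $w$ good if $\norm{g_w}\geq R^{1-\eps/2}$ and
$\norm{g_{w_1}\cdots g_{w_i}}\leq R^{1-\eps/8}$ for all $i$. Apply (R) with
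$\theta=\eps\gamma/8$ to $w$ and to its initial segments, the short ones being
harmless. We find $\kappa\leq\eps/2$ such that (c) holds and the words which
are not good have total weight at most $R^{-4\kappa}$. Choose $\delta>0$ so
small that $(1-\delta)^{-N}\leq R^{\kappa/2}$.

Smearing a unitary of $\V(\dc_1)$ over the group, we obtain a unit vector
$\Psi_0$ of finite size. Let $\chi=\int f(t)e^{itH}dt$, where $f$ is an even,
smooth probability density of compact support with
$\norm{\chi\Psi_0-\Psi_0}<\delta/10$. By irreducibility and Kaplansky's theorem
there are local contractions $A_1,A_2$, which we may take norm-smooth under the
group, such that $K_i=\pi(A_i)U(g_i)$ satisfies
$\norm{K_i\Psi_0-\Psi_0}<\delta/10$. Their adjoints $K_3,K_4$ have the same
form, with $g_3,g_4$. The selfadjoint contraction
\[
K=\tfrac14\,\chi\,(K_1+K_2+K_3+K_4)\,\chi
\]
has $\ip{\Psi_0}{K\Psi_0}>1-\delta$. So there is a smooth function $h$,
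vanishing below $1-\delta$, for which $\Psi=h(K)\Psi_0$ is a unit vector. It
lies in the range of $\chi$, hence in the domain of $H$.

Each of $\chi,K_i$ multiplies sizes by at most a constant. By Jackson's
theorem, $h$ is approximated on $[-1,1]$ by polynomials of degree $k$ with
error $C_jk^{-j}\norm{h}_{C^j}$, for every $j$. The coefficients of these
polynomials are at most $C^k$. Taking for $k$ a small multiple of $\log R$
proves (a).

Next, $\Psi=K^Nh_N(K)\Psi_0$ with $h_N(\lambda)=\lambda^{-N}h(\lambda)$, and
$\norm{h_N}_{C^j}\leq C_jN^jR^{\kappa/2}$. Let $\tilde h$ be the polynomial
approximation of $h_N$ of degree $\lfloor R^{\eps/4}\rfloor$. For good words put
\[
\Psi_w=(\chi K_{w_1}\chi)\cdots(\chi K_{w_N}\chi)\,\tilde h(K)\Psi_0 .
\]
These vectors satisfy (b). Finally, write every factor $\chi$ except the last as
an integral, and move the group elements to the right. Then $\Psi_w$ is an
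average of vectors $\pi(A)U(y)U(g_w)\chi\tilde h(K)\Psi_0$, where $A$ is a
contraction localized within the radius $CNR^{1-\eps/8}\leq R$. As $\chi$
decays rapidly in $H$, we may insert $\one(H\leq R^{\eps/4})$ next to it with an
error below $R^{-1}$. On the image of this spectral subspace under $U(g_w)$ we
have $P\cdot n_w\leq2R^{\eps/4}/\norm{g_w}$, which proves (d).
\end{proof}

Applying (a) with a small power of $R$ shows that
\begin{equation}\label{small}
U(e^X)\Psi\approx\Psi,\qquad|X|\leq R^{-\eps}.
\end{equation}

\subsection{The momentum transfer of the Connes cocycle}\label{Db}
We average over translations in order to speak of momentum transfer. Let
$k(y)=R^{-3/2}k_1(y/R)$, where $k_1\geq0$ is smooth, supported in the unit
ball and of $L^2$-norm one. On $L^2(\R^3;\Hil_\pi)$ define
\[
\bar\Phi(y)=k(y)U(y)\Phi,\qquad(\tilde U(y')\zeta)(y)=U(y')\zeta(y-y').
\]
The group $\tilde U$ implements $\beta$ on $B(\Hil_\pi)$, and
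$\norm{\tilde U(y)\bar\Phi-\bar\Phi}\leq C\norm{\Phi}|y|/R$. It is diagonalized
by taking the Fourier transform of $y\mapsto U(-y)\zeta(y)$, and we call the
spectral variable $q$. Let $\ph$ be the functional on $B(\Hil_\pi)$ induced by
\[
\eta=\bar\Psi^R\oplus\bigoplus_w(m/R)^{1/2}\bar\Psi_w .
\]
Up to a negligible error $\ph$ is the state of $\bar\Psi$, and the functional
of each $\bar\Psi_w$ is at most $R^C\ph$.

Moreover $\ph$ is faithful on every $\B(W)$. Indeed, let $p\in\B(W)$ be a
projection with $\ph(p)=0$. Then $\beta_y(p)\Psi^R=0$ for $y$ in an open set,
hence for all $y$ by the spectrum condition. For local $A$ it follows that
$\beta_y(p)\pi(A)\Psi^R=0$ on an open set, hence for all $y$. So $p=0$.

For the rest of Section \ref{D} let $W=W_{10R,10R}$, and put
$u_t^y=[D\tau_{W+y}:D\ph]_t\in\B(W+y)$ and $u_t=u_t^0$.

\begin{lemma}\label{cont}
Let $|t|\leq1$ and $\sigma=\exp(-R^\eps)$. Then\\
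(a) $\norm{\tilde U(y)u_t\eta-u_t^y\eta}\leq C(|y|/R)^{1/2}$;\\
(b) $\norm{\tilde U(y)u_t\eta-u_t\eta}\leq|y|^{1/20}$ for
$|y|\leq\sigma^{1/2}$.
\end{lemma}
\begin{proof}
Let $\ph_y$ be the functional of $\tilde U(y)\eta$. We have
$\beta_y(u_t)=u_t^y[D\ph:D\ph_y]_t$, so (a) follows from (M5). It suffices to
prove (b), with a better exponent, along the coordinate axes. For the $x$-axis
it follows from (a). So let $y\in\overline{W_o}$ be lightlike. Apply
Proposition \ref{pigeon} to $\M_s=\B(W+sy/|y|^{1/2})$ with
$3\ell=|y|^{-1/6}$. The functional $\ph$ is a mixture of vectors of size at
most $r=CR\exp R^{\eps/2}$. Lemma \ref{crude}, together with (\ref{mix}) for
$\mu=\ell^{-2}$ and a net of translations of mesh $1/\ell$, gives
$e^\pm\leq Cr^2/\ell$. Hence there is $|y'|\leq|y|^{1/2}$ with
$\norm{u_t^{y'+y}\eta-u_t^{y'}\eta}\leq Cr|y|^{1/12}\leq|y|^{1/15}$. Now use
(a) for $y'$ and for $y'+y$.
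\end{proof}

This continuity on a very short scale improves to near invariance over
distances almost as large as $R$.

\begin{prop}\label{transfer}
$u_t^y\eta\approx u_t\eta$ for $|t|\leq R^{-20\eps}$ and
$|y|\leq R^{1-21\eps}$.
\end{prop}
\begin{proof}
Put $S=R^{1-20\eps}$. Fix a word $w$ and write $n=n_w$, $\zeta=\bar\Psi_w$, so
that $\norm{\zeta}^2\leq R^\eps$. Let $\psi$ be the functional of $\zeta$, and
\[
F_t(y)=\ip{u_t\zeta}{\tilde U(y)u_t\zeta}=\int e^{iq\cdot y}d\nu_t(q).
\]
We first show that $\nu_t$ is concentrated near the plane $q\cdot n=0$.

\emph{Positivity.} For $|y|\leq R$, $\beta_{-y}(u_t)$ commutes with
$\pi(\A(\dc_R))$. If $\Phi$ is as in Lemma \ref{walk}d, the bounded function
$y\mapsto\beta_{-y}(u_t)\Phi$ has spectrum in $q\cdot n\geq-R^{-1+\eps}$, by the
spectrum condition. The Fourier transform of $k$ decays rapidly on the scale
$1/R$. Therefore
\begin{equation}\label{pos}
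\nu_{\pm t}\{q\cdot n<-2R^{-1+\eps}\}\leq C/R .
\end{equation}

\emph{Symmetry.} Let $\sigma^\ph$ and $\sigma^\tau$ be the modular groups on
$\B(W)$. Since $\psi\leq R^C\ph$, (M5) and the three lines theorem bound
$\psi\circ\sigma_z^\ph$ by $CR^\eps$ in a strip of width $1/\log R$. By
Cauchy's estimate $\norm{\psi\circ\sigma_t^\ph-\psi}\leq C|t|R^\eps\log R$. Up
to this error $\psi(u_t^*Xu_t)=\psi(\sigma_{-t}^\tau(X))$ for contractions
$X\in\B(W)$. Take $X=u_t\beta_y(u_t^*)$ with $y\in\overline{W_o}$, and use
$\sigma_{-t}^\tau(u_t^*)=u_{-t}$. Writing
$\Lambda=\Lambda_{W_o}(-t)$, we get
\begin{equation}\label{sym}
|F_{-t}(\Lambda y)-\overline{F_t(y)}|\leq R^{-18\eps},\qquad
y\in\pm\overline{W_o},\quad|y|\leq CS .
\end{equation}
Here $\Lambda(u,v,x)=(\lambda u,v/\lambda,x)$ with $|\log\lambda|=2\pi|t|$. The
vectors
\[
a=\Bigl(n_u,0,\frac{\lambda n_x}{1+\lambda}\Bigr)\in\overline{W_o},\qquad
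b=\Bigl(0,n_v,\frac{n_x}{1+\lambda}\Bigr)\in-\overline{W_o}
\]
satisfy $n=a+b=\lambda^{-1}\Lambda a+\lambda\Lambda b$.

\emph{A test function.} Consider the odd function
\[
\theta(p)=2\int_\sigma^S\frac{dr}{r}\int_0^1(1-s)\sin(rsp)\,\frac{ds}{s},
\qquad\theta'(p)=\int_\sigma^S\Bigl(\frac{\sin(rp/2)}{rp/2}\Bigr)^2dr .
\]
It is increasing, $|\theta|\leq CR^\eps$ and $\theta'(p)\leq\min(S,\pi/|p|)$.
Put
\[
\Theta(q)=\theta(q\cdot a)+\theta(q\cdot b),\qquad
\Theta_1(q)=\theta(q\cdot\Lambda a)+\theta(q\cdot\Lambda b).
\]
Then $\int\Theta\,d\nu_t+\int\Theta_1\,d\nu_{-t}$ is an integral of
$\operatorname{Im}(F_t(y)+F_{-t}(\Lambda y))$ over $y=rsa$ and $y=rsb$. Where
$rs\geq\sigma$ we use (\ref{sym}). Where $rs<\sigma$ this imaginary part is at
most $R^C(rs)^{1/20}$, by Lemma \ref{cont}b. Hence
\[
\int\Theta\,d\nu_t+\int\Theta_1\,d\nu_{-t}\leq CR^{-16\eps}.
\]
Outside the set in (\ref{pos}), the two decompositions of $n$ and the bounds on
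$\theta'$ give $\Theta,\Theta_1\geq-CR^{-19\eps}$. So the positive part of
$\Theta$ has $\nu_t$-integral at most $CR^{-16\eps}$.

Let $\Sigma=\{1/S\leq|q|\leq\sigma^{-3/4}\}$. For $q\in\Sigma$ we have
$\theta'\geq1/(C|q|)$ between $-q\cdot b$ and $q\cdot a$. Thus
$\Theta(q)\geq q\cdot n/(C|q|)$ if $q\cdot n\geq0$. Together with (\ref{pos}),
this gives
\begin{equation}\label{plane}
\nu_t\{q\in\Sigma\ |\ |q\cdot n_w|>R^{-3\eps}|q|\}\leq CR^{-13\eps}.
\end{equation}

\emph{The sum over words.} For fixed $q\neq0$ the directions $n$ with
$|q\cdot n|\leq R^{-3\eps}|q|$ lie in two arcs of length $R^{-\eps}$. By Lemma
\ref{walk}c the corresponding words have weight at most $2R^{-4\kappa}$. Apply
the Cauchy--Schwarz inequality to these words at each $q$, and (\ref{plane}) to
the others:
\[
\norm{\one_\Sigma(q)\,u_t\bar\Psi^R}\leq(2R^{-4\kappa}R^{2\kappa})^{1/2}
+CR^{-13\eps/2}.
\]
The other components of $\eta$ are negligible, and by Lemma \ref{cont}b so is
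the part of $u_t\eta$ with $|q|>\sigma^{-3/4}$. Hence $|q|\preceq1/S$ on
$u_t\eta$, and Lemma \ref{cont}a concludes the proof.
\end{proof}

\subsection{The entropy bound}\label{Dc}
\begin{teo}\label{growth}
Let $\Psi$ be as in Lemma \ref{walk}. There are projections
$p_R\in\B(W_{R,R})$ and $p_R'\in\B(W'_{-R,-R})$, of weight at most
$\exp R^{90\eps}$, such that $p_R\Psi\approx\Psi\approx p_R'\Psi$.
\end{teo}
\begin{proof}
For $|t|\leq R^{-20\eps}$, a boost $\Lambda_{W+y}(t)$ with $|y|\leq CR$ is a
small boost about the origin followed by a translation of length
$O(R^{1-20\eps})$. By (\ref{small}) it therefore changes $\ph$ negligibly.

\emph{Small energy.} Let $y$ be $R^{1-21\eps}(1,0,0)$ or
$R^{1-21\eps}(0,-1,0)$, and use the notation of Section \ref{Cb} for
$\M_s=\B(W+sy)$. We have no bound on $\log\Delta_s$ yet, so we subtract its
value with the help of an auxiliary variable. Let $e^{irG}$ be the shift by $r$
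on $L^2(\R)$. The operators $S_s\otimes e^{G/2}$ are nested, with phases
$J_s\otimes\one$ and squared moduli $\tilde\Delta_s=\Delta_s\otimes e^G$. Let
$f$ be a unit vector of $L^2(\R)$ supported in $|t|\leq R^{-20\eps}$, with
$\norm{f'}\leq CR^{20\eps}$. For $i=0,1$ the vector
$\zeta_i(t)=f(t)\Delta_i^{it}\eta$ satisfies
$\norm{(\log\tilde\Delta_i)\zeta_i}\leq CR^{20\eps}$. By Proposition
\ref{transfer}, $\zeta_0\approx\zeta_1$. So Lemma \ref{graph} applies to
$\zeta_1$ with $\ell=R^{21\eps}$. By (\ref{rel}), on an interval of length
$R^{-63\eps}$,
\[
\int|f(t)|^2\,\norm{\hat J_su_t^y\xi_s-\hat J_{s'}u_t^y\xi_{s'}}^2\,dt\approx0 .
\]
Now $u_t^y\eta\approx u_t\eta$, and the latter vector induces
$\ph\circ\sigma_{-t}^\tau\approx\ph$ on $\M_0$. By (M5) the cone vector
$u_t^y\hat J_su_t^y\xi_s$ is $\approx\xi_s$, that is,
$\hat J_su_t^y\xi_s\approx(u_t^y)^*\xi_s$. Hence $\xi_s\approx\xi_{s'}$ on the
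interval. By (\ref{JJ}), $\hat P_u\preceq R^{-1+84\eps}$ on $\xi_s$ for the
first choice of $y$, and the same holds for $\hat P_v$ with the second.

Let $\xi$ be the cone vector of $\ph$ for $W_1=W_{11R,11R}$. By (\ref{dia2}),
$\hat P_u,\hat P_v\preceq R^{-1+85\eps}$ on $\xi$. By (M5),
$\hat\Delta_{W_1}^{it}\xi\approx\xi$ for $|t|\leq R^{-20\eps}$. The boosts of
$W_2=W_{41R,41R}$ differ from those of $W_1$ by translations in $u,v$ of length
$O(R|t|)$. Consequently
\begin{equation}\label{K2}
\log\hat\Delta_{W_2}\preceq R^{86\eps}\quad\text{on }\xi .
\end{equation}

\emph{Iteration.} Let $p\in\B(W_{20R,20R})$ be a projection. Apply (\ref{mix}),
with $\mu=R^{-2}$, to its translates by a net of mesh $1/R$ in the ball
$|y|\leq R$. This gives a projection $p_1\in\B(W_1)$ with
$\tau(p_1)\leq CR^8\tau(p)$, such that
$\ph(\one-p_1)^{1/2}=\norm{(\one-\bar p_1)\xi}$ exceeds $\norm{(\one-p)\Psi}$
by at most a negligible amount. Lemma \ref{prop} and (\ref{K2}) turn $p_1$ into
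a projection $q\in\B(W_2)$. For some $|y|\leq R$ we have
$\norm{(\one-q)U(y)\Psi}\leq\norm{(\one-q)\bar\Psi}$, and
$\beta_{-y}(q)\in\B(W_{40R,40R})$. Altogether, uniformly in $\ell$,
\[
e^+(\Psi,\B(W_{40R,40R}),\ell+R^{87\eps})\leq
e^+(\Psi,\B(W_{20R,20R}),\ell)+\text{negligible}.
\]
At a distance of order $R^\eps$, $e^+$ is negligible for $\ell=R^{3\eps}$, by
Lemmas \ref{crude} and \ref{walk}a. We reach the distance $R$ in $O(\log R)$
doublings, and the sum of the errors is still negligible. This gives $p_R$.
The rotation by $\pi$ in the $(x^1,x^2)$-plane exchanges $W_{R,R}$ and
$W'_{-R,-R}$, and preserves the properties in Lemma \ref{walk}. The same proof
for the rotated vector gives $p_R'$.
\end{proof}

\section{Finiteness of the statistics}\label{E}
We now fix $\eps=10^{-5}$ and the corresponding vector $\Psi$. We consider the
very asymmetric wedges
\[
W=W_{L,R},\qquad L=R^{0.01},
\]
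and denote by $\xi_R\in\Hil_{22}$ the cone vector of $\Psi$ for $\B(W)$. We
first locate the null energy of $\xi_R$ on the two horizons, and then show that
$\xi_R$ converges.

\subsection{Localization of the null energy}\label{Ea}
For $L\leq X\leq R$ let $r_X(x)=\min\{1,(|x|/X-1)_+\}$. This profile vanishes
for $|x|\leq X$ and equals $1$ for $|x|\geq2X$.

\begin{lemma}\label{loc}
On $\xi_R$ we have
\[
\hat P_v\preceq2R^{-0.96},\qquad\hat P_{r_X}\preceq R^{0.05}X^{-2},\qquad
\hat P^-_{r_X}\preceq R^{1.04}X^{-2}.
\]
\end{lemma}
\begin{proof}
Let $0\leq F\leq\min(f,R^2)$, where $f$ is convex and
$\dc_{L/2}\subset g_aW'$ for all affine $a\leq f$. We claim that
$\hat P_F\preceq R^{0.04}$ on $\xi_R$. Put $\ell=R^{0.01}$. The projections
$p_{R^2}$ and $p'_{R^2}$ of Theorem \ref{growth} have weight at most
$\exp R^{0.002}$. The first shows that $e^+(\Psi,\B(W),\ell)$ is negligible.
Take $\Phi\approx\Psi$ of size at most $L/2$. For a projection $q\in\B_F$ with
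$\tau_F(q)\leq e^{-\ell}$, Lemma \ref{weak} with $W_1=W_{-R^2,-R^2}$ gives
\[
\norm{q\Phi}^2\approx\ip{p'_{R^2}\Phi}{q\Phi}\approx0 .
\]
So $e^-(\Psi,\B_F,\ell)$ is negligible too. Add to the state of $\Psi$ a
faithful functional of norm $1/R$, which changes cone vectors negligibly. Then
Proposition \ref{pigeon} and (\ref{JJ}) give $\hat P_F\preceq(3\ell)^3$ on some
$\xi_s$, and the claim follows from (\ref{dia2}).

For the first estimate take $F=f=R/2$. For the second take $F=(X^2/L)r_X$ and
$f=(X/L)(|x|-X)_+$. An affine $a\leq f$ has slope $|k|\leq X/L$ and
$a(0)\leq-|k|X$. On $\dc_{L/2}$ we get
\[
a(x)+\tfrac{k^2}{4}(L-u)\leq|k|\bigl(\tfrac L2-X+\tfrac38X\bigr)\leq0<v+R ,
\]
so $\dc_{L/2}\subset g_aW'$ by (\ref{tilt}). The third estimate is the mirror
version, with $F=(X^2/R)r_X$ and $f=(X/R)(|x|-X)_+$.
\end{proof}

The horizon $\{v=-R\}$ is far from the charge, so the region $|x|\leq R^{2/3}$
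on it subtends a small angle. Little energy can pass through it.

\begin{lemma}\label{Pu}
$\hat P_u\preceq R^{-0.2}$ on $\xi_R$.
\end{lemma}
\begin{proof}
Let $X=R^{2/3}$, $G=1-r_X$ and $G_j=G(\cdot-4jX)$ for $1\leq j\leq R^{1/4}$. As
$\sum G_j\leq1$, Proposition \ref{lift}b gives
$\sum\hat P^-_{G_j}\leq\hat P_u$. So
$\ip{\Psi}{\hat P^-_{G_j}\Psi}\leq CR^{-1/4}$ for some $j$. Consider the null
rotation about the origin which preserves the planes $v=\mathrm{const}$ and
shifts $x$ by $4jX$ on the plane $v=-R$. Its parameter is $O(R^{-1/12})$, so it
changes $\Psi$ negligibly, by (\ref{small}). It is the product of an
$x$-translation and a transformation $g_a$ of that plane. By Proposition
\ref{lift}c it conjugates $\hat P_G^-$ to $\hat P^-_{G_j}$ on $\Hil_\pi$. Hence
$\hat P_G^-\preceq R^{-0.24}$ on $\Psi$, and $\hat P_G^-\preceq R^{-0.23}$ on
$\xi_R$ by (\ref{dia2}). By Lemma \ref{loc}, $\hat P^-_{r_X}\preceq R^{-0.29}$
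on $\xi_R$. The two operators add up to $\hat P_u$.
\end{proof}

\begin{prop}\label{Pv}
$\hat P_v\preceq2R^{-1.05}$ on $\xi_R$.
\end{prop}
\begin{proof}
By (\ref{spec}) and the two previous lemmas, $\hat P_x\preceq3R^{-0.58}$ on
$\xi_R$. Put $X=R^{0.55}$. The $x$-translation by $4X$ then changes $\xi_R$
negligibly. Lemma \ref{loc} gives $\hat P_{r_X}\preceq R^{-1.05}$ on $\xi_R$,
and by covariance the same holds for the profile $r_X(\cdot-4X)$. The sum of
these two profiles is at least $1$, and Proposition \ref{lift}b concludes the
proof.
\end{proof}

\subsection{The vacuum vector and the index}\label{Eb}
The exponent in Proposition \ref{Pv} exceeds one, and this is what the final
argument needs.

\begin{teo}\label{main}
Let $\A$ be a Poincar\'e covariant net in a vacuum representation on Minkowski
space of dimension $\geq3$, satisfying Haag duality and the
Bisognano--Wichmann property, as in Section \ref{Ba}. Every irreducible DHR
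representation of $\A$ which is Poincar\'e covariant with positive energy has
finite statistics.
\end{teo}
\begin{proof}
Let $y$ be the translation in $u,v$ taking the wedge with parameter $R$ to the
one with parameter $2R$. Then $|y_v|=R$ and $|y_u|\leq R^{0.01}$. By Lemma
\ref{Pu} and Proposition \ref{Pv}, $\hat U(y)\xi_R\approx\xi_R$. The vector on
the left lies in the natural cone of the smaller wedge, and on the algebra of
that wedge $\xi_R$ and $\xi_{2R}$ induce the same state. By (M5),
$\xi_{2R}\approx\xi_R$. Negligible errors are summable along $R=2^k$, so
$\xi_{2^k}$ converges to a unit vector $\xi\in\Hil_{22}$, with
$\hat P_u\xi=\hat P_v\xi=0$. The distance from $\xi$ to the natural cone of a
translate of $W_o$ does not depend on the translate, hence it is zero.

The support of $\xi$ in $\B(W_o)$ is the projection onto
$\overline{\Lk(W_o)'\xi}$. This subspace is invariant under $e^{-is\hat P_u}$
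and $e^{is\hat P_v}$ for $s\geq0$, hence for all $s$, since the generators are
positive. So the support lies in $\bigcap\B(W_{L,c})=\C\one$. Thus $\xi$ induces
a faithful state $\ph$ on $\B(W_o)$, and $\Omega\oplus\xi$ is cyclic and
separating for $\Lk(W_o)$. By (M2) its modular group $\tilde\Delta^{it}$ has
the same commutation relations with $\hat P_u,\hat P_v$ as
$\hat\Delta_{W_o}^{it}$. On $\Hil_\pi$ we have
$\hat\Delta_{W_o}^{it}\tilde\Delta^{-it}=[D\tau_{W_o}:D\ph]_t$. This element of
$\B(W_o)$ is therefore invariant under the translations in $u,v$, and so is a
scalar. Hence $\tau_{W_o}$ is a finite multiple of $\ph$.

By rotation covariance $\tau_{W_o'}$ is finite as well. Since
$D_{W_o'}=D_{W_o}^{-1}$, the operator valued weights $T_{W_o}$ and $T_{W_o'}$
are dual to each other in the sense of Kosaki \cite{Kos}, and both are bounded.
So $\rho(\A(W_o))\subset\A(W_o)$ has finite index.

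Finite statistics now follows from the index-statistics theorem of Longo
\cite{Lo1}; we include the argument. The relative commutant of the inclusion
is finite dimensional, hence spanned by eigenoperators $z$ of the boosts. Then
$z\xi$ is an eigenvector of the boosts, so it is annihilated by $\hat P_u$ and
$\hat P_v$. As above, $z$ is translation invariant and thus a scalar. There is
therefore only one conditional expectation $E$ onto $\rho(\A(W_o))$, and
$E(X)\geq\alpha X$ for $X\geq0$ and some $\alpha>0$ \cite{PP}. Let $\phi$ be a
left inverse of $\rho$ obtained by transporting the charge to infinity within
$W_o'$. The same limit defines $\phi$ on $\A(W_o)$, and $\rho\phi=E$. If the
statistics parameter were zero, the symmetrizers $E_n\in(\rho^n,\rho^n)$ would
satisfy $\phi(E_n)=E_{n-1}/n$ \cite{DHR1}. They would all be nonzero, and
$\alpha\leq1/n$ for every $n$, a contradiction.
\end{proof}

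\section{Concluding remarks}
(1) By Theorem \ref{main}, every irreducible covariant DHR sector of positive
energy has a conjugate \cite{DHR2} and occurs in the canonical field net
\cite{DR}. In \cite{LMR} it is shown that a covariant DHR representation
containing an infinite spin representation must have infinite statistics. When
the hypotheses of both results hold, this possibility is now excluded.\\[3pt]
(2) The dimension enters twice. Section \ref{D} needs a Lorentz group whose
random walks leave in many directions, and Section \ref{E} needs a direction
along the edge. Neither is available for the examples of \cite{Fre2,Car,LX}.
Only a three-dimensional Poincar\'e subgroup plays a role in the
estimates.\\[3pt]
(3) Lorentz covariance of the sector and the Bisognano--Wichmann property are
used in an essential way. We make no claim about sectors which are only
translation covariant. Nor do we treat charges localized in spacelike cones,
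since Lemmas \ref{crude} and \ref{weak} use localization in bounded regions.

\appendix
\section{Modular theory and random products}\label{X}
We list the results quoted in the text. For weights, spatial derivatives and
standard forms we refer to \cite{Tak}, and for standard subspaces to
\cite{Lo3}. Statements (M1) and (M2) also hold with $t$ and $e^{iP}$ replaced
by $-t$ and $e^{-iP}$.\\[5pt]
\textbf{(M1) Half-sided modular inclusions \cite{Wie,AZ,Lo3} - } Let
$\K_0\subset\K_1$ be standard subspaces. Suppose that
$\Delta_0^{it}\K_1\supset\K_1$ for all $t\geq0$, or that
$\Delta_1^{it}\K_0\subset\K_0$ for all $t\geq0$. Then there is $P\geq0$ with
\[
\Delta_1^{it}\Delta_0^{-it}=e^{i(1-e^{2\pi t})P},\quad\K_1=e^{iP}\K_0,\quad
J_1J_0=e^{2iP},\quad\Delta_0^{it}P\Delta_0^{-it}=e^{2\pi t}P .
\]
If the subspaces come from von Neumann algebras $\N_0\subset\N_1$ and a common
cyclic and separating vector, then $e^{iP}\N_0e^{-iP}=\N_1$.\\[5pt]
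\textbf{(M2) Borchers' theorem and its converse \cite{Bor,Lo3} - } Let $\K$ be
a standard subspace and $P$ selfadjoint. If $P\geq0$ and $e^{isP}\K\supset\K$
for $s\geq0$, then $\Delta^{it}P\Delta^{-it}=e^{2\pi t}P$ and $JPJ=P$. If these
two relations hold, then $e^{isP}\K\supset\K$ for $s\geq0$ if and only if
$P\geq0$.\\[5pt]
\textbf{(M3) The Borchers--Arveson theorem \cite{Arv} - } If $P\geq0$ and
$e^{isP}$ normalizes a von Neumann algebra $\Rc$, the induced automorphisms are
implemented by a group in $\Rc$ with positive generator. If $\Rc$ is a factor,
exactly one such generator $P'$ has spectrum starting at $0$. We call it
minimal. Then $P=P'+P''$ with $P''\geq0$ affiliated with $\Rc'$.\\[5pt]
\textbf{(M4) Density in Hilbert algebras \cite[Theorem VI.1.26]{Tak} - } A left
bounded vector of a left Hilbert algebra is the limit of a sequence in the
algebra whose left multiplications are uniformly bounded and converge
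strongly.\\[5pt]
\textbf{(M5) Normal functionals - } Cone vectors satisfy
$\norm{\xi_{\ph_1}-\xi_{\ph_2}}^2\leq\norm{\ph_1-\ph_2}$. For faithful
functionals and $|t|\leq1$,
\[
\norm{([D\ph_1:D\ph_2]_t-\one)\xi_{\ph_2}}\leq
C\norm{\xi_{\ph_1}-\xi_{\ph_2}},
\]
by the inequality $|\lambda^{it}-1|\leq C|\lambda^{1/2}-1|$ applied to the
relative modular operator. If $\ph$ is faithful and $0\leq\psi\leq M\ph$, then
$t\mapsto\psi\circ\sigma_t^\ph$ extends analytically to
$|\operatorname{Im}t|<1/2$, with norm at most $M\norm{\ph}$. To see this, write
$\psi=\ph^{1/2}A\ph^{1/2}$ in Haagerup's $L^1$, with $\norm{A}\leq M$, and use
H\"older's inequality.\\[5pt]
\textbf{(R) Random products \cite[Chapters 13, 14]{BQ} - } Any $g\in SO_0(2,1)$
is a rotation followed by a boost of rapidity $\log\norm{g}$ in some direction,
its boost direction. Let $g$ be a product of $N$ independent elements with a
common finitely supported law, whose support generates a Zariski dense
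semigroup. By results of Furstenberg, Le Page and Guivarc'h there is $\gamma>0$
with the following property. For each $\theta>0$ there is $c>0$ such that, for
large $N$, the event $|\log\norm{g}-\gamma N|>\theta N$ has probability at most
$e^{-cN}$. So does the event that the boost direction lies in a given arc of
length $e^{-\theta N}$, uniformly in the arc.

\end{document}
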